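# The Onsager–Yang formula for doubly periodic planar Ising models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the spontaneous magnetization of the Ising model with arbitrary positive periodic couplings on the square lattice, and on every other reduced periodic planar graph. Its square is a ratio of two Riemann theta functions of the spectral curve. We deduce that on every doubly periodic planar graph the magnetization is an algebraic function of the edge weights and has a convergent Puiseux expansion at the critical point. The formula follows from an exact limit law for height differences in the gaseous phases of periodic dimer models.

## 1. Introduction

Let $G$ be a locally finite $\mathbb Z^2$-periodic planar graph whose faces are bounded discs. Let $J_e>0$ be periodic couplings, and put $x_e=\tanh\beta J_e$. The spontaneous magnetization at a vertex $v$ is $M_v=\langle\sigma_v\rangle^+_\beta$.

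### Previous results

The free energy and the critical point $\beta_c$ are known for all such models, by Cimasoni and Duminil-Copin [CD] and, on $\mathbb Z^2$, by Li [Li]. Much less is known about $M_v$.

- Onsager announced, and Yang [Y] derived, its value on the homogeneous square lattice. Formulas for other particular lattices with small unit cells followed.
- Baxter [B1, B2] extended the formula to Z-invariant couplings. Chelkak, Izyurov and Mahfouf [CIM] gave a complete proof on isoradial graphs. On $\mathbb Z^2$ with period $L\times L$, this covers an $O(L)$-dimensional family inside the $2L^2$-dimensional space of couplings.
- There are determinantal representations for periodic couplings on $\mathbb Z^2$ [Li] and for layered models [CHM].
- For general periodic graphs, Mahfouf [M] recently identified the critical exponent:

$$\lim_{\beta\downarrow\beta_c}\frac{\log M_v(\beta)}{\log(\beta-\beta_c)}=\frac18. \tag{1}$$

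To my knowledge, no closed formula was known for general periodic couplings, even on $\mathbb Z^2$, and $M_v$ was not known to be algebraic.

### New results

Call $G$ *reduced* if no strand of its medial graph is closed or crosses itself, and no two strands cross more than once. This condition does not involve the couplings. The square, triangular, hexagonal and kagome lattices satisfy it.

Define a bipartite graph $\Gamma_G$ as in [CD, D1]. Replace each edge $e$ of $G$ by a rectangle. The two sides parallel to $e$ get weight $2x_e/(1+x_e^2)$, and the two sides crossing $e$ get weight $(1-x_e^2)/(1+x_e^2)$. In each corner of $G$, join the two adjacent rectangles by an edge of weight $1$.

Let $\Sigma$ be the spectral curve of $\Gamma_G$, with genus $g$ and period matrix $\Omega$ in the homology basis of Section 2. With $\mathbf e=(1,0,\dots,0)$, put

$$\vartheta_s(t)=\sum_{n\in\mathbb Z^g+s\mathbf e}\exp(i\pi\, n\cdot\Omega n+2\pi i\, n\cdot t),\qquad s\in\mathbb C,\ t\in\mathbb C^g .$$

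For reduced $G$, each face $f$ of $\Gamma_G$ carries a point $t_f\in\mathbb R^g/\mathbb Z^g$, obtained from the Kenyon–Okounkov divisor by the Abel map (Section 2). Write $t_v$ for the point of the face containing $v$.

**Theorem A.** Let $G$ be reduced, with arbitrary positive periodic couplings, and let $\beta\ne\beta_c$. Then

$$\boxed{\,M_v^2=\frac{|\vartheta_{1/2}(t_v)|}{\vartheta_0(t_v)}\,}$$

For $g=1$ and $t_v=0$ this reads $M_v=k^{1/4}$, where $k$ is the elliptic modulus. That is the Onsager–Yang–Baxter formula.

**Theorem B.** Let $G$ be any doubly periodic planar graph as above, and let $\beta>\beta_c$.

1. $M_v$ is the limit of the values given by Theorem A along an explicit family of periodic couplings on the square lattice.
2. $M_v$ is algebraic over the field generated by the $x_e$. There is also a nonzero integer polynomial $Q$ with $Q(x,M_v(x))=0$ throughout the ordered phase.
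3. For small $\beta-\beta_c>0$, $M_v$ is a convergent power series in $(\beta-\beta_c)^{1/p}$, for some integer $p\ge1$.

Part 3 and (1) immediately give the sharp critical behaviour. This is the only use of [M].

**Corollary.** For every doubly periodic planar Ising model there are $B_v>0$ and $\eta>0$ such that

$$M_v(\beta)=B_v(\beta-\beta_c)^{1/8}\bigl(1+O((\beta-\beta_c)^\eta)\bigr)\qquad\text{as }\beta\downarrow\beta_c.$$

Theorem A follows from a result on dimers. Normalize height differences to have mean zero.

**Theorem C.** Consider a gaseous phase of the dimer model on a minimal periodic bipartite graph. For every face $f$ and every $\tau\in\mathbb Z^2\setminus\{0\}$, the height difference $h(f+N\tau)-h(f)$ converges in law to $\xi_1-\xi_1'$ as $N\to\infty$. Here $\xi,\xi'\in\mathbb Z^g$ are independent, each with law proportional to

$$\exp\bigl(-\pi(n-t_f)\cdot(\operatorname{Im}\Omega)^{-1}(n-t_f)\bigr),\qquad n\in\mathbb Z^g .$$

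### Method

The key idea comes from [CIM, Sections 3.2 and 4.1]. The product of two solutions of the lattice Dirac equation is a closed discrete form. So the value of an observable next to its branch point can be recovered by pairing it with discrete exponentials and moving the contour to infinity. In [CIM] this shows that the Z-invariant magnetization does not depend on the site.

For general couplings the magnetization does depend on the site. We pair the observable with each exponential separately and regard the result as a function on $\Sigma$. Its poles and monodromy identify it as a ratio of theta functions. This determines the answer up to a factor independent of the site. In place of the gluing argument of [CIM], we find that factor by Hadamard's theorem.

Moving a branch point one face at a time also appears in Dubédat's work on critical dimers [D2]. Theta formulas of a similar shape were found for certain $2\times2$ Toeplitz symbols in [IJK, IMM]. Discrete Gaussians describe a different dimer quantity, the heights of facets in the Aztec diamond [BN].

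## 2. Spectral data

Let $\Gamma$ be a $\mathbb Z^2$-periodic planar bipartite graph with bounded faces and positive periodic weights. Let $K=(K_{wb})$ be a periodic Kasteleyn matrix, with rows indexed by white vertices.

A *zig-zag path* turns maximally left at white vertices and maximally right at black ones. We assume that $\Gamma$ is *minimal*: no zig-zag path is closed or uses an edge twice, and no two of them share two edges visited in the same order. In a minimal graph, zig-zag paths are simple, and two paths with the same homology class on the torus share no edge.

For $z\in(\mathbb C^*)^2$, let $\hat K(z)$ be the finite matrix of the map $\psi\mapsto\psi K$ on functions satisfying $\psi_{w+n}=z^n\psi_w$. Put

$$P(z)=\det\hat K(z),\qquad \ell(z)=(\log|z_1|,\log|z_2|).$$

The *amoeba* is $\ell(\{P=0\})$. After absorbing a magnetic field into the weights, a *gaseous phase* means that $0$ lies in a bounded component of the complement of the amoeba. We assume this.

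Then $K$ is invertible on $\ell^2$, and the entries of $K^{-1}$ decay exponentially. Distinct edges $w_ib_i$ are all occupied with probability $\det[K_{w_ib_i}K^{-1}_{b_iw_j}]$ [KOS].

We use four facts from the spectral theory of Kenyon–Okounkov [KO], Goncharov–Kenyon [GK] and Fock [F], in the form for positive weights developed by Boutillier, Cimasoni and de Tilière [BCT].

**(S1) The curve.** Let $\Sigma$ be the compact Riemann surface of $\{P=0\}$, of genus $g$. Its real locus consists of $g+1$ ovals $A_0,\dots,A_g$. The zeros and poles of $z_1,z_2$, called *points at infinity*, lie on $A_0$. The map $\ell$ sends $A_1,\dots,A_g$ homeomorphically onto the boundaries of the bounded components of the complement of the amoeba.

These $g$ ovals extend to a symplectic homology basis by cycles $B_j$ whose classes change sign under complex conjugation. Let $\omega$ be the vector of holomorphic forms normalized on $A_1,\dots,A_g$. Its matrix $\Omega$ of $B$-periods is purely imaginary.

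We number and orient the ovals so that **$\ell(A_1)$ winds once positively around $0$**.

**(S2) Labels.** Each zig-zag path has a label, which is a point at infinity. Labels are periodic, and paths with the same label have the same homology class. For a white corner $(w,f)$ of a face $f$, let $\alpha(w,f)$ be the label of the path through that corner. There is a map $d$ from white vertices and faces to divisors on $\Sigma$, unique up to an additive constant, with

$$d(f)-d(w)=\alpha(w,f).$$

**(S3) Discrete exponentials.** For each white vertex $w$, each of $A_1,\dots,A_g$ has exactly one point where all cofactors of row $w$ of $\hat K$ vanish. Let $D_w$ be the sum of these $g$ points. There are meromorphic functions $\psi_w$ on $\Sigma$ with

$$\sum_w\psi_wK_{wb}=0,\qquad \psi_{w+n}=z^n\psi_w,\qquad \operatorname{div}\frac{\psi_w}{\psi_{w'}}=D_w-D_{w'}+d(w)-d(w').$$

For each face $f$ there is $t_f\in\mathbb R^g/\mathbb Z^g$ such that, for every corner $(w,f)$, the zero divisor of

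$$u\longmapsto\vartheta_0\Bigl(t_f+\int_{\alpha(w,f)}^u\omega\Bigr)$$

is $D_w$. In particular, $t_{f'}-t_f$ is the Abel image of $d(f')-d(f)$.

**(S4) Deformation.** For $a\in\mathbb R^g$ there are positive periodic weights with the same spectral curve and labels, and with every $t_f$ replaced by $t_f+a$. They depend continuously on $a$ and equal the given weights at $a=0$. One obtains them by shifting the parameter $t$ in Fock's formula for the weights.

Poisson summation shows that $\vartheta_0>0$ on $\mathbb R^g$. For $t$ real and $\xi$ the discrete Gaussian of Theorem C centred at $t$, it also gives

$$R(t,s):=\frac{\vartheta_s(t)}{\vartheta_0(t)}=\mathbb E\,e^{2\pi is\xi_1}. \tag{2}$$

As a meromorphic function of $t\in\mathbb C^g$, $R$ is multiplied by $e^{2\pi is}$ under $t\mapsto t+\mathbf e$. It is invariant under the other standard generators of $\mathbb Z^g+\Omega\mathbb Z^g$. Hence

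$$Q_f(s):=R(t_f,s)R(t_f,-s)$$

is well defined. It is an even, $1$-periodic entire function of order at most $2$.

A *ray* is an infinite dual path that is eventually periodic under a nonzero translation. For a point at infinity $\alpha$, let $d_\alpha$ be the coefficient of $\alpha$ in $d$, and put $n_\alpha=(\operatorname{ord}_\alpha z_1,\operatorname{ord}_\alpha z_2)\neq0$.

**Lemma 1.** From every face $f$ there is a ray with period $n_\alpha$ such that $d_\alpha(w)\ge d_\alpha(f)$ for every edge $wb$ that it crosses.

*Proof.* By (S3), translation by $n$ adds $n\cdot n_\alpha$ to $d_\alpha$. On faces, $d_\alpha$ changes only across zig-zag paths labelled $\alpha$. These paths are simple, non-crossing and equally oriented, and $d_\alpha$ increases by one across each of them in the same direction.

So the faces with $d_\alpha\ge d_\alpha(f)$ are exactly those on one side of a simple bi-infinite path. They form a connected set in the dual graph. This set contains a tail of any dual path with period $n_\alpha$. Join $f$ to such a tail inside the set.

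The two zig-zag paths through an edge $wb$ have different labels. Hence $d_\alpha(w)$ is the minimum of $d_\alpha$ on the two adjacent faces, and the claim follows. ∎

## 3. A Cauchy formula at the branch point

Fix a white vertex $o$ of degree $m$, and normalize $\psi_o=1$ and $d(o)=0$. Lift $\Gamma$ to the universal cover of $\mathbb R^2\setminus\{o\}$. Let $\varrho$ be the counterclockwise deck transformation. The edges at $o$ lift to edges $e_j=ob_j$, $j\in\mathbb Z$, in counterclockwise order. Let $f_j$ be the lifted face between $e_j$ and $e_{j+1}$.

Let $\lambda=e^{2\pi is}\ne1$. A *$\lambda$-spinor* is a function $\Psi$ on lifted black vertices such that:

- $\Psi\circ\varrho=\lambda\Psi$;
- $\Psi$ is bounded on each sector of finite angle;
- $K\Psi=0$ at every lifted white vertex. There is no condition at $o$.

Since $\lambda\neq1$, there is a unique sequence $(c_j)$ with

$$c_j-c_{j-1}=K_{ob_j}\Psi(b_j),\qquad c_{j+m}=\lambda c_j. \tag{3}$$

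**Proposition 2.** There are lifts $t_j\in\mathbb R^g$ of the points $t_{f_j}$, independent of $s$, with the following property. If $\vartheta_s(t_0)\ne0$, then for every $\lambda$-spinor $\Psi$ there is a constant $C$ with

$$c_j=C\,R(t_j,s)\qquad\text{for all }j.$$

Moreover, $C=0$ implies $\Psi=0$.

*Proof.* **Step 1: pairing with an exponential.** The direction $\nu=-\ell/|\ell|$ is defined away from the points at infinity. It extends continuously to $\Sigma$ by $\nu(\alpha)=n_\alpha/|n_\alpha|$.

It winds once along $A_1$ and zero times along $A_2,\dots,A_g$. It also winds zero times along each $B_j$, because it is invariant under conjugation. Define the connected covering surface

$$\tilde\Sigma=\{(u,\varphi)\in\Sigma\times\mathbb R:\ \nu(u)=(\cos\varphi,\sin\varphi)\}.$$

Take $\tilde u=(u,\varphi)$ with $u$ neither at infinity nor in $D_o$. To a dual step crossing a lifted edge $wb$ with $w$ on its left, assign

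$$\psi_w(u)K_{wb}\Psi(b), \tag{4}$$

and assign the opposite value to the reverse step. This form is closed around white vertices because $K\Psi=0$, and around black vertices because $\psi K=0$.

Since $|\psi_w(u)|=O(e^{\ell(u)\cdot w})$, the form decays exponentially in the sector $|\arg-\varphi|\le\pi/4$. It therefore has a unique primitive $\Phi(\tilde u;F)$ on lifted faces $F$ that tends to $0$ at infinity in this sector.

The primitive equals minus the sum of (4) along any lifted ray from $F$ that ends in the sector. The convergence is locally uniform in $u$. Thus, away from the points at infinity, $\Phi(\cdot\,;F)$ is meromorphic with poles bounded by $D_o$. By uniqueness,

$$\Phi((u,\varphi+2\pi);\varrho F)=\lambda\,\Phi((u,\varphi);F). \tag{5}$$

**Step 2: points at infinity.** Given $F$ and $\alpha$, lift the ray of Lemma 1 so that it starts at $F$. Its limiting angle defines a lift $\tilde\alpha\in\tilde\Sigma$, which does not depend on $s$ or $\Psi$.

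For $\tilde u$ near $\tilde\alpha$, compute $\Phi(\tilde u;F)$ along this ray. In each period, $\psi_w$ is multiplied by $z^{n_\alpha}$, which vanishes at $\alpha$. Each term has order at least $d_\alpha(F)$ at $\alpha$, by Lemma 1 and (S3). So the sum is meromorphic at $\tilde\alpha$, and

$$\operatorname{ord}_{\tilde\alpha}\Phi(\cdot\,;F)\ge d_\alpha(F). \tag{6}$$

**Step 3: identification.** By (3) and $\psi_o=1$, the function

$$\rho(\tilde u)=c_j-\Phi(\tilde u;f_j)$$

does not depend on $j$. By (3) and (5), $\rho(u,\varphi+2\pi)=\lambda\rho(u,\varphi)$.

We have $d(f_j)=\alpha_j$, where $\alpha_j=\alpha(o,f_j)$. So (6) shows that $\rho$ is holomorphic at one lift of each point at infinity, and hence at all lifts. It also gives lifts $\tilde\alpha_j$ with

$$\rho(\tilde\alpha_j)=c_j.$$

Fix a real lift $t_0$ of $t_{f_0}$ and put

$$r(\tilde u)=R\Bigl(t_0+\int_{\tilde\alpha_0}^{\tilde u}\omega,\ s\Bigr).$$

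By the winding numbers in Step 1, $r$ is single-valued on $\tilde\Sigma$ and has the same multiplier as $\rho$. Also $r(\tilde\alpha_j)=R(t_j,s)$ for real lifts $t_j$ that do not depend on $s$.

Up to a nonvanishing factor, $\vartheta_s(t)$ equals $\vartheta_0(t+s\Omega\mathbf e)$. The numerator of $r$ is not identically zero, because $\vartheta_s(t_0)\neq0$. By Riemann's theorem, its zero divisor $D'$ on $\Sigma$ has degree $g$ and is non-special. The denominator has zero divisor $D_o$.

Hence $\rho/r$ is a meromorphic function on $\Sigma$ with poles bounded by $D'$. It is therefore a constant $C$, which gives $c_j=CR(t_j,s)$.

**Step 4: the case $C=0$.** Now all $c_j$ vanish and $\Phi(\cdot\,;f_0)\equiv0$. Suppose that $\Phi(\cdot\,;F)\equiv0$, and let $F'$ be adjacent to $F$ across $wb$. Then

$$\Phi(\cdot\,;F')=\pm\psi_wK_{wb}\Psi(b).$$

At $\alpha=\alpha(w,F')$, the function $\psi_w$ has order exactly $d_\alpha(F')-1$. This contradicts (6) unless $\Psi(b)=0$, in which case $\Phi(\cdot\,;F')\equiv0$. Induction over faces gives $\Psi=0$. ∎

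For a dual path $\pi$, let $\varepsilon_\pi(e)$ be its signed number of crossings of the edge $e$. A crossing counts $+1$ when the white endpoint is on the left. Put

$$K^\pi_{wb}=\lambda^{\varepsilon_\pi(wb)}K_{wb}.$$

Reversing $\pi$ has the same effect as replacing $s$ by $-s$.

**Corollary 3.** Let $\pi$ be a ray from $f$, and suppose $\vartheta_{-s}(t_f)\ne0$.

(a) $K^\pi$ is injective on $\ell^2$.

(b) Suppose that $K^\pi$ is invertible, and that the step from $f$ to $f'$ crosses the edge $ob$ with the white vertex $o$ on its left. Then

$$1+(\lambda^{-1}-1)K^\pi_{ob}\,(K^\pi)^{-1}_{bo}=\frac{R(t',-s)}{R(t,-s)},$$

where $t,t'$ are lifts of $t_f,t_{f'}$ that do not depend on $s$ or $\pi$.

*Proof.* The case $\lambda=1$ is trivial. Otherwise let $o$ be a white vertex of $f$, the given one in part (b). Take $f_0$ above $f$, and $f_1$ above $f'$ in part (b). Extend $\pi$ backwards inside $f$ so that it starts at $o$.

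On the universal cover, let $n$ be the integer-valued function that increases by one on crossing a lift of $\pi$ from right to left. Normalize it to vanish on $e_1,\dots,e_m$ near $o$. Then $n\circ\varrho=n+1$, and $n$ is bounded on sectors. Also $n(w)-n(b)=\varepsilon_\pi(wb)$ on lifted edges.

Suppose that $\Psi\in\ell^2$ and $K^\pi\Psi=\kappa\delta_o$. Then $\lambda^{-n}\Psi$ is a $\lambda^{-1}$-spinor. Its sequence (3) satisfies $c_j-c_{j-1}=K^\pi_{ob_j}\Psi(b_j)$ for $1\le j\le m$. Summing over these $j$ gives

$$\kappa=(\lambda^{-1}-1)c_0.$$

If $\kappa=0$, then $c_0=0$. Proposition 2 gives $C=0$ and so $\Psi=0$. This proves (a).

If $\kappa=1$, the left side in (b) equals $1+(c_1-c_0)/c_0=c_1/c_0$. Proposition 2 evaluates this ratio. ∎

## 4. Proof of Theorem C

For a finite dual path $\pi$, let $Y_\pi$ be the sum of $\varepsilon_\pi(e)$ over occupied edges. The normalized height difference between its endpoints is $Y_\pi-\mathbb EY_\pi$. Expanding the product $\prod_e(1+(\lambda^{\varepsilon_\pi(e)}-1)\mathbf 1_e)$ gives

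$$\mathbb E\,\lambda^{Y_\pi}=\det(K^\pi K^{-1}). \tag{7}$$

This is the determinant of a finite-rank perturbation of the identity.

Choose a simple bi-infinite dual path $\gamma$ with period $\tau$, by lifting a simple non-contractible dual cycle from the cylinder $\mathbb R^2/\mathbb Z\tau$. For a face $f$ on $\gamma$, let $\gamma_N$ be the part of $\gamma$ from $f$ to $f+N\tau$. Let $\gamma_+$ and $\gamma_-$ be the parts after and before $f$.

The next lemma uses only that $P\neq0$ on the unit torus. The weights may be complex or zero.

**Lemma 4.** There is an integer $q$ such that the limit

$$\mathcal E_f(s)=\lim_{N\to\infty}\lambda^{-qN}\det(K^{\gamma_N}K^{-1})$$

exists for all $s\in\mathbb C$. It is holomorphic in the weights. As a function of $s$ it is $1$-periodic and entire of order at most $2$, and $\mathcal E_f(s)=1+O(s^2)$.

If $\mathcal E_f(s)=0$, then $K^{\gamma_+}$ or $K^{\gamma_-}$ is not injective on $\ell^2$. For positive weights, $q=\mathbb EY_{\gamma_1}$.

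*Proof.* Let $\mathcal H$ be the $\ell^2$ space of edges crossed by $\gamma$. For such an edge $e=wb$, put

$$(V\Psi)(e)=(\lambda^{\varepsilon_\gamma(e)}-1)K_{wb}\Psi(b),\qquad S\delta_e=\delta_w.$$

Then $K^\gamma=K+SV$. Also $K^\gamma=UKU^{-1}$, where $U$ multiplies by $\lambda$ on the left of $\gamma$ and by $1$ on the right. So the operator $L=I+VK^{-1}S$ on $\mathcal H$ is invertible, with

$$L^{-1}=I-VUK^{-1}U^{-1}S. \tag{8}$$

The operator $L$ commutes with translation by $\tau$. It therefore has a matrix symbol $\phi(\zeta)$, analytic near $|\zeta|=1$. The quantity $\det(K^{\gamma_N}K^{-1})$ is the block Toeplitz determinant of $\phi$ with $N$ blocks.

By (8), both $\phi$ and $\phi^{-1}$ are Laurent polynomials in $\lambda$. Also $\phi=I$ at $\lambda=1$. Hence $\det\phi=\lambda^q$, where the integer $q$ is independent of $\zeta$ by continuity. For positive weights, differentiating at $\lambda=1$ and averaging over $\zeta$ gives $q=\mathbb EY_{\gamma_1}$.

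We now use the Szegő–Widom theorem [W]. For a smooth matrix symbol whose determinant has no zeros and winding number zero, it states that the $N$-block Toeplitz determinant, divided by the $N$-th power of the geometric mean of $\det\phi$, tends to $\det(T(\phi)T(\phi^{-1}))$. Here $T$ denotes the half-infinite Toeplitz operator.

Let $\Pi$ be the projection of $\mathcal H$ onto the edges crossed by $\gamma_+$. The theorem gives

$$\mathcal E_f=\det\nolimits_{\Pi\mathcal H}(\Pi L\Pi L^{-1}\Pi)=\det(I-\Pi L\Pi^\perp L^{-1}\Pi). \tag{9}$$

Put $\Lambda=|\lambda|+|\lambda|^{-1}$. By the exponential decay of $K^{-1}$, the $j$-th singular value of $\Pi L\Pi^\perp$ is at most $C\Lambda e^{-cj}$. By (8), $\|L^{-1}\|\le C\Lambda^2$. The constants are locally uniform in the weights. So (9) is holomorphic in $s$ and in the weights, and

$$|\mathcal E_f(s)|\le\prod_j(1+C\Lambda^3e^{-cj})\le e^{C'(1+|s|^2)}.$$

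Both $\Pi L\Pi^\perp$ and $\Pi^\perp L^{-1}\Pi$ vanish at $s=0$. Hence $\mathcal E_f=1+O(s^2)$.

Finally, suppose $\mathcal E_f(s)=0$. Then $\Pi L\Pi$ or $\Pi L^{-1}\Pi$ has a null vector $y\ne0$ in $\Pi\mathcal H$.

In the first case, $\Psi=K^{-1}Sy$ satisfies $y=-\Pi V\Psi$. So $\Psi\neq0$ and $K^{\gamma_+}\Psi=S(y+\Pi V\Psi)=0$.

In the second case, $L^{-1}y$ is a nonzero null vector of $\Pi^\perp L\Pi^\perp$ in $\Pi^\perp\mathcal H$. The same argument then applies to $\gamma_-$. ∎

Return to positive weights. For any face $f$, put

$$\chi_{f,N}(s)=\mathbb E\exp\bigl(2\pi is\,(h(f+N\tau)-h(f))\bigr).$$

For $f$ on $\gamma$ we have $\chi_{f,N}\to\mathcal E_f$. Lemma 4 and Corollary 3(a) show that

$$Q_f(s)\ne0\ \Longrightarrow\ \mathcal E_f(s)\ne0. \tag{10}$$

**Lemma 5.** For adjacent faces $f,f'$ and all complex $s$ near $0$,

$$\frac{\chi_{f',N}(s)}{\chi_{f,N}(s)}\longrightarrow\frac{Q_{f'}(s)}{Q_f(s)}.$$

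*Proof.* Exchanging $f$ and $f'$ if necessary, assume that the step from $f$ to $f'$ crosses $ob$ with the white vertex $o$ on its left.

Let $\pi_N$ follow a fixed path from $f$ to $\gamma$, then $N$ periods of $\gamma$, and then the translated fixed path backwards to $f+N\tau$. Obtain $\pi_N'$ by adding the step $f'\to f$ at the start and the step $f+N\tau\to f'+N\tau$ at the end. By periodicity, $\mathbb EY_{\pi_N}=\mathbb EY_{\pi'_N}$. So the ratio in question is a ratio of determinants (7).

For $s$ near $0$, all the operators involved are close to $K$ in norm, uniformly in $N$. Their inverses are therefore uniformly bounded. As $N\to\infty$, $K^{\pi_N}$ converges strongly to $K^\pi$ for a ray $\pi$ from $f$. Hence the inverses converge strongly too.

Adding the first step is a rank-one perturbation. It multiplies the determinant by

$$1+(\lambda^{-1}-1)K^{\pi_N}_{ob}(K^{\pi_N})^{-1}_{bo}.$$

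By Corollary 3(b), this tends to $R(t',-s)/R(t,-s)$.

For the last step, translate by $-N\tau$ and reverse the path. The same argument gives the factor $R(t',s)/R(t,s)$. Multiplying the two factors proves the lemma. ∎

Fix consecutive faces $f,f'$ on $\gamma$. Lemma 5 and analytic continuation give an identity of meromorphic functions:

$$c(s):=\frac{\mathcal E_f(s)}{Q_f(s)}=\frac{\mathcal E_{f'}(s)}{Q_{f'}(s)}. \tag{11}$$

It remains to show that $c=1$.

**Lemma 6.** For almost every $a\in\mathbb R^g$, the functions $Q_f$ and $Q_{f'}$ of the deformed model (S4) have no common zero.

*Proof.* The difference $\delta=t_{f'}-t_f$ is the Abel image of a difference of two distinct points. Since $g\geq1$, it is nonzero in the Jacobian. For signs $\kappa,\kappa'$, consider the two hypersurfaces

$$\vartheta_0(t+\kappa s\Omega\mathbf e)=0,\qquad \vartheta_0(t+\delta+\kappa's\Omega\mathbf e)=0$$

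in the space of $(t,s)\in\mathbb C^{g+1}$. We claim that no common irreducible component contains a point with $t$ real.

If $\kappa=\kappa'$, there is no common component. Indeed, the theta divisor of a Jacobian is irreducible and is not invariant under any nonzero translation.

If $\kappa\ne\kappa'$, a common component is invariant under both flows $(t,s)\mapsto(t\pm y\Omega\mathbf e,s+y)$. It is therefore invariant under translations of $s$. If it contains $(t,s)$, then it contains $(t,0)$, so $\vartheta_0(t)=0$. This is impossible for real $t$.

Thus the common zeros with $t$ real lie in an analytic set of dimension at most $g-1$. Its projection to $\mathbb C^g$ lies in countably many complex submanifolds of positive codimension. Each of these meets $\mathbb R^g$ in a null set. ∎

For $a$ as in Lemma 6, (10) and (11) show that $c$ is entire and has no zeros. It is a quotient of entire functions of order at most $2$, so it has order at most $2$. By Hadamard's theorem, $c$ is the exponential of a polynomial of degree at most $2$.

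Periodicity rules out a quadratic term. Since $c(s)=1+O(s^2)$, we get $c=1$.

So $\mathcal E_f=Q_f$ for almost every $a$. Both sides are continuous in $a$, so the identity also holds at $a=0$.

Lemma 5 now gives $\chi_{f,N}(s)\to Q_f(s)$ for every face $f$ and all complex $s$ near $0$. By (2), the moment generating functions of the height differences converge near $0$ to that of $\xi_1-\xi_1'$. This proves Theorem C. ∎

## 5. Proof of Theorem A

Let $G_n=G/n\mathbb Z^2$. For edge weights $y$ on $G_n$, let $Z_n(y)$ be the sum of $\prod_{e\in H} y_e$ over even subgraphs $H$. Write $K(y)$ for the corresponding Kasteleyn matrix of $\Gamma_G$. We use the following facts from [CD, Theorem 1.1, Corollary 1.2, Section 2, Theorem 3.1 and Lemma 4.2].

**(I1)** Let $K_{n,i}(y)$, $1\le i\le4$, be the Kasteleyn matrices on the torus with periodic or antiperiodic boundary conditions. There are signed versions $Z_{n,i}$ of the sum $Z_n$ such that

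$$Z_n=\tfrac12\sum_i\pm Z_{n,i},\qquad Z_{n,i}(y)^2=\pm2^{-|V(G_n)|}\prod_e(1+y_e^2)\,\det K_{n,i}(y).$$

**(I2)** The polynomial $P$ has no zero on the unit torus if and only if $\beta\ne\beta_c$. Up to a monomial factor, $P(z)=P(z^{-1})$. Its Newton polygon has positive area.

**(I3)** The free energy is analytic at every $\beta\ne\beta_c$.

The next lemma is an infinite-volume form of Dubédat's bosonization identity [D1]. We allow $x_e=1$, meaning that the spins at the two ends of $e$ are forced to agree.

**Lemma 7.** Suppose that the weights $x_e\in[0,1]$ are periodic and that $P\ne0$ on the unit torus. Let $\pi$ be a simple path in $G$ from $v$ to $v'$, viewed as a dual path of $\Gamma_G$. Then

$$\lim_{n\to\infty}\langle\sigma_v\sigma_{v'}\rangle_{G_n}^2=\det(K^\pi K^{-1})\big|_{\lambda=-1}.$$

*Proof.* Let $y$ agree with $x$ off $\pi$, and treat its entries on $\pi$ as variables. Put $p_{n,i}(y)=Z_{n,i}(y)/Z_{n,i}(x)$.

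The entries of $K_{n,i}(x)^{-1}$ are Riemann sums converging to those of $K^{-1}$. So (I1) gives

$$p_{n,i}(y)^2\longrightarrow\Delta(y):=\prod_{e\in\pi}\frac{1+y_e^2}{1+x_e^2}\ \det(K(y)K^{-1}).$$

The $p_{n,i}$ have degree at most one in each variable and equal $1$ at $y=x$. Hence all four converge to the unique polynomial $p$ with $p^2=\Delta$ and $p(x)=1$.

The ratio $Z_n(y)/Z_n(x)$ is a linear combination of the $p_{n,i}$. Its coefficients sum to $1$ and have modulus at most $1/2$. So it also converges to $p$.

By the high-temperature expansion, $\langle\sigma_v\sigma_{v'}\rangle_{G_n}$ is the value at $y=x$ of the polynomial

$$\prod_{e\in\pi}y_e\cdot Z_n(y^{-1})/Z_n(x),$$

where only the entries on $\pi$ are inverted. Inverting $y_e$ preserves $2y_e/(1+y_e^2)$ and changes the sign of $(1-y_e^2)/(1+y_e^2)$. Thus $K(y^{-1})=K(y)^\pi$ with $\lambda=-1$. It follows that $\prod_{e\in\pi} y_e^2\cdot\Delta(y^{-1})$ tends to the stated determinant as $y\to x$. ∎

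For $\beta\neq\beta_c$, (I3) implies that the free and plus states have the same two-point functions, by the standard argument of [Gr, Theorem 4.63]. By Griffiths' inequalities, the torus correlations converge to this common value. The plus state is mixing, so Lemma 7 gives

$$M_v^4=\lim_{N\to\infty}\det(K^{\pi_N}K^{-1})\big|_{\lambda=-1} \tag{12}$$

for any simple paths $\pi_N$ from $v$ to $v+N\tau$.

Now let $G$ be reduced. We check the hypotheses of Theorem C.

*Minimality.* Each medial strand of $G$ gives two zig-zag paths of $\Gamma_G$. They run in opposite directions and visit their common edges in opposite orders. Two zig-zag paths from different strands share one edge for each crossing of the strands, and so share at most one edge. No zig-zag path is closed or repeats an edge, because strands are neither closed nor self-crossing. Thus $\Gamma_G$ is minimal.

*Gaseous phase.* By (I2), the origin lies in a component of the complement of the amoeba. This component is convex and centrally symmetric. If it were unbounded, it would contain a line, which is impossible when the Newton polygon has positive area. So it is bounded.

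By (7), (12) and Theorem C,

$$M_v^4=\bigl|\mathbb E\,e^{i\pi(\xi_1-\xi_1')}\bigr|=R(t_v,\tfrac12)^2.$$

This is Theorem A. ∎

## 6. Proof of Theorem B

**Step 1: algebraicity for reduced graphs.** Suppose that $G$ is reduced and $M_v\ne0$. Let $\Bbbk$ be the algebraic closure of $\mathbb Q(x)$ in $\mathbb C$.

The curve $\Sigma$ and its points at infinity are defined over $\Bbbk$. So are the points of $D_w$, by the description through cofactors in (S3). For a corner $(w,f)$ of the face containing $v$, the class

$$\mathcal L=D_w-\alpha(w,f)\in\operatorname{Pic}^{g-1}(\Sigma)$$

is therefore defined over $\Bbbk$.

Riemann's theorem identifies the Jacobian with $\operatorname{Pic}^{g-1}(\Sigma)$ so that $t_v$ corresponds to $\mathcal L$. Under this identification, $\{\vartheta_0=0\}$ corresponds to the divisor $\Theta$ of effective classes. The divisor $\Theta$ and the $2$-torsion point $\epsilon=\Omega\mathbf e/2$ are defined over $\Bbbk$.

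Put $F=\vartheta_{1/2}/\vartheta_0$. Then $F^2$ is a rational function with divisor $2(\Theta+\epsilon)-2\Theta$. It is thus a constant multiple of a rational function $r$ defined over $\Bbbk$. Shifting the summation index in $\vartheta_s$ gives $F(t+\epsilon)=1/F(t)$. By Theorem A,

$$M_v^8=\frac{F(t_v)^2}{F(t_v+\epsilon)^2}=\frac{r(\mathcal L)}{r(\mathcal L+\epsilon)}\in\Bbbk .$$

**Step 2: arbitrary graphs as limits.** Draw $G$ periodically in a sufficiently fine square grid. Represent vertices by disjoint finite trees, and edges by internally disjoint paths joining these trees.

Define weights $\hat x$ on the grid as follows. On the path representing $e$, one edge gets weight $x_e$. All other edges of the paths and trees get weight $1$. Unused edges get weight $0$. This represents the Ising model on $G$, together with independent isolated spins. Identify $v$ with a vertex of its tree.

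Erase the edges of weight zero from the bipartite graph of the grid. What remains is $\Gamma_G$, with corner edges subdivided into odd paths of unit weights, together with disjoint contractible cycles of unit weights.

Each extra cycle has two matchings. Apart from these choices, dimer configurations on the torus correspond, with the same weights and homology classes. The polynomial $P$ is a sum over these configurations, with monomials and signs determined by homology [KOS]. So the two polynomials agree up to a nonzero constant, a monomial and substitutions $z_i\mapsto\pm z_i$.

In particular, $P\ne0$ on the unit torus at $\hat x$ and at all nearby weights. Let $W$ be the quantity $\mathcal E_f(1/2)$ of Lemma 4 for the horizontal grid line through $v$. It is holomorphic in the grid weights near $\hat x$.

Lemma 7 applies at $\hat x$, where the torus correlations are those of $G$. So the argument for (12) gives

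$$M_v^8=W(\hat x)^2. \tag{13}$$

The same identity holds for the square-lattice model with weights

$$\hat x_e(\delta)=(1-\delta)\hat x_e+\delta/2\in(0,1)$$

for small $\delta>0$. Theorem A applies to that model. Continuity of $W$ proves part 1.

**Step 3: algebraicity for arbitrary graphs.** The field $k=\mathbb Q(x)$ is countable. By Step 1, for each small $\delta>0$ there is a nonzero polynomial $Q\in k[X,Y]$ with

$$Q\bigl(\delta,W(\hat x(\delta))\bigr)=0.$$

One such polynomial works for uncountably many $\delta$. By analyticity, it works for all $\delta$ near $0$. Divide it by the largest possible power of $X$ and set $\delta=0$. By (13), $M_v$ is algebraic over $k$.

The ordered phase is open in the space of weights $x$, by [CD, Theorem 1.1]. It is connected, by monotonicity. On it, $M_v$ is positive, and real-analytic by (13).

The ordered phase is covered by the countably many relatively closed sets $\{Q(x,M_v(x))=0\}$, where $Q$ ranges over nonzero integer polynomials. By Baire's theorem, one of these sets has an interior point. By analyticity, it is the whole phase. This proves part 2.

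**Step 4: the critical expansion.** For each $\beta>\beta_c$, part 2 gives an integer polynomial $Q$ such that $Q(x(\beta),\cdot)$ is nonzero and vanishes at $M_v(\beta)$. One polynomial works for uncountably many $\beta$. By analyticity,

$$Q(x(\beta),M_v(\beta))=0\qquad\text{for all }\beta>\beta_c .$$

The coefficients of $Q(x(\beta),\cdot)$ are analytic at $\beta_c$ and are not all identically zero. By the Newton–Puiseux theorem, its roots near $\beta_c$ are convergent Puiseux series in $\beta-\beta_c$.

Distinct series take distinct values for small $\beta-\beta_c>0$, so the continuous function $M_v$ coincides with one of them. That series has no negative powers, because $M_v\le1$. This proves part 3. ∎
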